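\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[From 1342 to a pattern that is not $P$-recursive]
{Asymptotic enumeration of $12\cdots k\oplus231$-avoiding permutations\\
From 1342 to a single pattern that is not $P$-recursive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
B\'ona proved that 1342-avoiding permutations have an algebraic generating
function and growth rate 8. The pattern 1342 is the first member of the family
$q_k=12\cdots k\,(k+2)(k+3)(k+1)$. We prove that for every $k$ the number of
$q_k$-avoiding permutations of length $n$ is
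$(k-1+\sqrt8)^{2n}\exp(-(\gamma_k+o(1))n^{1/5})$, where
$\gamma_k=\gamma(k-1)^{2/5}(k-1+\sqrt8)^{-3/5}$ and $\gamma$ is a positive
absolute constant. The same holds for permutations with any fixed number of
occurrences of $q_k$. It follows that these numbers are not $P$-recursive when
$k\ge2$. In particular, the conjecture of Noonan and Zeilberger fails for the
single pattern 12453.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $S_{n,r}(q)$ be the number of permutations of length $n$ with exactly $r$
occurrences of the pattern $q$, and let $S_n(q)=S_{n,0}(q)$. Put
\[q_k=12\cdots k\,(k+2)(k+3)(k+1),\]
so that $q_1=1342$ and $q_2=12453$. B\'ona \cite{B97} enumerated the
$q_1$-avoiding permutations, and concluded that $S_n(q_1)$ is $P$-recursive with
growth rate 8. We treat the whole family, and show that for all fixed $k\ge1$ and
$r\ge0$,
\begin{equation}\label{main}
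S_{n,r}(q_k)=(k-1+\sqrt8)^{2n}\exp\left(-\left(\gamma\,
\frac{(k-1)^{2/5}}{(k-1+\sqrt8)^{3/5}}+o(1)\right)n^{1/5}\right),
\end{equation}
where $\gamma>0$ is an absolute constant. We deduce that $S_{n,r}(q_k)$ is
{\em not} $P$-recursive for any $k\ge2$ and $r\ge0$. Thus 1342 is the only member
of the family whose avoiders have a $P$-recursive counting sequence. As far as we
know, no single pattern had been proved to have a stretched exponential factor,
or a counting sequence that is not $P$-recursive.

The main step is a new result on 1342 itself. The left-to-right minima of a
permutation trace a Dyck path, whose height we call the height of the
permutation. Let $\rho_h$ be the radius of convergence of the generating function
of 1342-avoiding permutations of height at most $h$. We prove that
\begin{equation}\label{kappa}
\kappa=\lim_{h\to\infty}h^{4/3}(8\rho_h-1)
\end{equation}
exists and is positive and finite. The constant in \eqref{main} is
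\[\gamma=\frac5{\sqrt2}\,\varpi^{4/5}\kappa^{3/5},\qquad\text{where}\quad
\varpi=\int_0^1\sqrt{z^{-4/3}-1}\,dz=\frac{\sqrt\pi\,\Gamma(1/4)}{2\,\Gamma(3/4)}.\]

The exponent $1/5$ arises as follows. Deleting the left-to-right minima $k-1$
times turns a $q_k$-avoider into a 1342-avoider, whose path must lie below the
$k-1$ paths removed. Those paths behave like random walks, so lifting them to
height $h$ costs $\exp(-ch^2/n)$. By \eqref{kappa}, keeping the last path below
$h$ costs $\exp(-cn/h^{4/3})$. The two costs balance at $h=n^{3/5}$.

We have no closed form for $\kappa$, and we do not identify the $o(1)$ term in
\eqref{main}.

\subsection{Definitions and background}
As in \cite{B97}, a permutation is {\em indecomposable} if no proper nonempty
prefix consists of its largest entries. A sequence is {\em $P$-recursive} if it
satisfies a nontrivial linear recurrence with polynomial coefficients.
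Equivalently, its generating function is {\em $D$-finite}, that is, it satisfies
a nontrivial linear differential equation with polynomial coefficients.

Gessel \cite{Ge} proved $P$-recursiveness for monotone patterns and raised the
general question. Noonan and Zeilberger \cite{NZ} conjectured a positive answer
for any finite set of patterns and any prescribed numbers of occurrences.
Garrabrant and Pak \cite{GP} disproved this with a very large set of patterns, and
Zinn-Justin \cite{ZJ} has shown that a few patterns suffice. These examples leave
open the case of one pattern; see Vatter \cite{Va}.

The growth rates $(k-1+\sqrt8)^2$ are due to B\'ona \cite{B05}, whose idea of
deleting left-to-right minima is our starting point. \'Ulfarsson \cite{Ul}
recently gave a polynomial-time algorithm for $S_n(q_k)$ and computed
$S_n(12453)$ for $n\le150$. Stretched exponential factors have been predicted
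from numerical data for 1324 \cite{CGZ} and for several patterns of length five
\cite{CCGI}.

Heights of order $n^{3/4}$, which is the scale behind \eqref{kappa}, are known for
other trees governed by catalytic equations \cite{Ch,CC}, and a stable random walk
along a branch also appears in \cite{CC}. The recursions of Section 3 resemble
that of Derrida and Retaux \cite{DR}, and their continuous limit has the form of
Simon's equation for the $A$-function \cite{Si}. We use no results from these four
papers.

For series $f$ and $g$, we write $f\preceq g$ for coefficientwise inequality and
$f^+$ for the coefficientwise positive part. The letters $c$ and $C$ denote
positive constants that may change from line to line.

\section{The correspondence between permutations and forests}

A Dyck path $P$ has {\em size} $|P|=n$ if it has $n$ up steps. We write $P\le Q$
if $|P|=|Q|$ and $P$ is nowhere above $Q$. We identify $P$ with the plane forest
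of which it is the contour. Thus up steps are vertices in preorder, peaks are
leaves, and the {\em level} of a vertex is the height at which its step ends. Let
$\partial P$ be the path obtained by deleting the two steps of every peak of $P$.

Assign the values $n,\dots,1$ to the up steps of $P$, and the positions
$1,\dots,n$ to its down steps. A permutation $p$ {\em fits} $P$ if, for each $i$,
the step of the value $p_i$ precedes the step of the position $i$. There is a
lowest path $P(p)$ that $p$ fits, and $p$ fits $P$ if and only if $P(p)\le P$. The
peaks of $P(p)$ are the left-to-right minima of $p$, and $P(p)$ is a tree if and
only if $p$ is indecomposable. Let $W(P)$ be the number of 1342-avoiding
permutations $p$ with $P(p)=P$.

\begin{lemma}\label{chain}
We have $S_n(q_k)=\sum W(P_k)$, the sum being over all chains of Dyck paths
$P_1,\dots,P_k$ with $|P_1|=n$ and $P_{j+1}\le\partial P_j$ for $j<k$.
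\end{lemma}

\begin{proof}
Let $p'$ be the pattern formed by the entries of $p$ that are not left-to-right
minima. We have $P(p)=P$ exactly when $p$ has an entry at each peak of $P$ and its
other entries fit the remaining steps. So $p\mapsto(P(p),p')$ is a bijection onto
the pairs $(P,p')$ with $P(p')\le\partial P$.

Let $j\ge2$. The last $j+2$ entries of a copy of $q_j$ in $p$ form a copy of
$q_{j-1}$ in $p'$. Conversely, a copy of $q_{j-1}$ in $p'$ starts with its
smallest entry, which is preceded in $p$ by a smaller one. Hence $p$ avoids $q_j$
if and only if $p'$ avoids $q_{j-1}$. Now iterate.
\end{proof}

A {\em $\beta(0,1)$-labeling} of a plane tree gives its vertices nonnegative
integer labels. Leaves get 0, the root gets the sum of the labels of its children,
and any other vertex gets at most one more than that sum. We use the following
known result.

\begin{proposition}[\cite{B97,CJS,Tu}]\label{known}
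If $P$ is a tree, then $W(P)$ is its number of $\beta(0,1)$-labelings. The
generating function of $\beta(0,1)$-labeled trees by number of edges is
$(8x^2+12x-1+(1-8x)^{3/2})/(32x^2)$.
\end{proposition}

The first assertion is the bijection proving \cite[Theorem 1]{B97}, which builds
the underlying tree from the left-to-right minima alone. Bloom and Elizalde
\cite{BE} give another approach to these numbers. Since 1342 is indecomposable,
$W$ is multiplicative over the trees of a forest.

For a power series $f(y)$ put
\[\Delta f=\Big[\frac{(2+y)^2}{2y}\,f\Big]_{\ge0},\]
where the bracket discards negative powers of $y$. Attach to each forest $P$ a
polynomial $f_P(y)$, multiplicative over its trees, as follows. A single vertex
gets 1, and a root above a nonempty forest $P$ gets $\Delta f_P$. With $v=1+y/2$
we have $\Delta v^i=1+v+\dots+v^{i+1}$. So $f_P(0)$ is the number of
$\beta(0,1)$-labelings of the tree consisting of a root above $P$. As
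$\Delta f\succeq f$ for $f\succeq0$, it follows that $W(P)\le f_P(0)$.

Let $T_t(x,y)$ and $G_t(x,y)$ be the sums of $x^{|P|}f_P(y)$ over the trees and
the forests, respectively, of height at most $t$. Then
\begin{equation}\label{rec}
T_0=0,\qquad G_t=\frac1{1-T_t},\qquad T_{t+1}=x+x\,\Delta(G_t-1).
\end{equation}
If $I_h(m)$ counts indecomposable 1342-avoiders of length $m$ and height at most
$h$, then $\sum_mI_h(m)x^m=xG_{h-1}(x,0)$.

Let $T(y)$ and $G(y)$ be the limits of $T_t(1/8,y)$ and $G_t(1/8,y)$ as
$t\to\infty$. Proposition \ref{known} gives $G(0)=5/4$. By \eqref{rec} we have
$[y^{\ell+1}]G\le4[y^\ell]G$, so all coefficients are finite, and
\[(2+y)^2G^2-AG+16y=0,\qquad A=y^2+18y+5.\]
The discriminant is $R^2$, where $R=(1-y)^{3/2}(25-y)^{1/2}$. Therefore
\[G=\frac{A+R}{2(2+y)^2},\qquad T=1-\frac{A-R}{32y},\qquad G(1)=\frac43,\qquad
[y^\ell]T\sim c\,\ell^{-5/2}.\]

The linearization of \eqref{rec} at this fixed point is the operator
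\[\cL f=\tfrac18\Delta(G^2f)=[\phi f]_{\ge0},\qquad
\phi=\frac{(2+y)^2G^2}{16y}=\frac{A+R}{A-R}.\]
The series $\phi=\sum_{i\ge-1}\phi_iy^i$ has nonnegative coefficients, with
$\phi_{-1}=25/64>1/3$. Also $\phi(y)-1$ is positive on $(0,1)$ and is asymptotic
to $6^{-1/2}(1-y)^{3/2}$ as $y\to1$. So $\phi$ is the step distribution of a
centered random walk, and $\cL$ is the transition operator of this walk killed at
$-1$.

Let $\tau_\ell$ be the time at which the walk started at $\ell$ hits $-1$, with
$\tau_{-1}=0$. Its probability generating function is $U(s)^{\ell+1}$, where
$\phi(U(s))=1/s$. Hence $1-U(s)\sim c(1-s)^{2/3}$ as $s\to1$. It follows that
$\tau_\ell/\ell^{3/2}$ converges in law to a positive stable variable $\Theta$ of
index $2/3$.

Write $\|f\|=\sum_\ell|f_\ell|$ for $f=\sum f_\ell y^\ell$. The numbers
$\Pp(\tau_0>i)$ and $\|\cL^iT\|$ are the tail sums of the coefficients of $U$ and
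of $U\cdot T(U)$. So Karamata's Tauberian theorem \cite[Chapter XIII]{Fe} gives
\begin{equation}\label{tails}
\Pp(\tau_0>i)\sim c\,i^{-2/3},\qquad\|\cL^iT\|\sim c_1i^{-2/3},\qquad
\sum_{i<t}\|\cL^iT\|\le c_2t^{1/3}.
\end{equation}

We also need the seminorms
\[\|f\|_j=\sum_\ell|f_\ell|\,\psi_j(\ell),\qquad
\psi_j(\ell)=\Pp(\tau_{\ell-1}\le j).\]
They increase with $j$, and $|f(0)|=\|f\|_0\le\|f\|_j\le\|f\|$. Since
$\psi_j(\ell+\ell')\le\psi_j(\ell)\psi_j(\ell')$, and by conditioning on the first
step,
\begin{equation}\label{norms}
\|fg\|_j\le\|f\|_j\|g\|_j,\qquad\|\cL f\|_j\le\|f\|_{j+1}.
\end{equation}

\section{Forests of bounded height}

In this section $x=(1+\eps)/8$ and $\eps=\lambda h^{-4/3}$, where $\lambda$ is
fixed and $h\to\infty$. Write $T_t^\eps$ and $G_t^\eps$ for $T_t$ and $G_t$ at
this value of $x$, and put $Z_t=T_t^\eps-T_t^0$. As a series in $\eps$ and $y$,
$Z_t$ has nonnegative coefficients, and they increase with $t$. By \eqref{rec},
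coefficientwise in both variables,
\begin{equation}\label{Z}
Z_{t+1}=\eps T^0_{t+1}+\frac{1+\eps}8\,\Delta\frac{(G_t^0)^2Z_t}{1-G_t^0Z_t}
\ \preceq\ \eps T+(1+\eps)\,\cL\frac{Z_t}{1-GZ_t}.
\end{equation}

\begin{lemma}\label{easy}
{\rm(i)} We have $\|G-G_t^0\|\le C/t$ and $\|T^0_{t+1}-T^0_t\|\le C/t^2$.

{\rm(ii)} There is $\lambda_0>0$ such that $\|Z_t\|\le C/h$ whenever
$0\le\lambda\le\lambda_0$ and $t\le h$.
\end{lemma}

\begin{proof}
(i) Let $d_t=\|T-T_t^0\|$. Setting $y=1$ gives
$\|G-G_t^0\|=\frac{16}9d_t/(1+\frac43d_t)$. Since
$\|\frac18\Delta f\|\le\frac9{16}\|f\|$, we get $d_{t+1}\le d_t/(1+\frac43d_t)$,
so $d_t\le3/(4t)$. Next,
$T^0_{t+2}-T^0_{t+1}\preceq\cL(T^0_{t+1}-T^0_t)$. Thus the norms of the increments
are nonincreasing, and their tail sums are the $d_t$. This gives the second bound.

(ii) Suppose that $\|Z_i\|\le2c_2\lambda/h$ for all $i<t$. Then \eqref{Z} gives
$Z_{i+1}\preceq\cL Z_i+\eps T+Q_i$ with $\|Q_i\|\le C\lambda^2/h^2$. Iterating and
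using \eqref{tails}, we get $\|Z_t\|\le(c_2\lambda+C\lambda^2)/h$. This completes
the induction if $\lambda$ is small.
\end{proof}

For $a,b>0$ and real $h>0$, define a power series in $\lambda$ by
\[F_h(\lambda;a,b)=h\sum_\ell\Pp(\tau_\ell\le bh)\,[y^\ell]Z_{\lfloor ah\rfloor}.\]

\begin{lemma}\label{conv}
Each coefficient of $F_h(\lambda;a,b)$ has a finite limit as $h\to\infty$.
\end{lemma}

\begin{proof}
By Lemma \ref{easy}(ii), the $F_h$ are uniformly bounded on a disc around 0. By
Vitali's theorem it suffices to prove convergence for real $\lambda\le0$ in that
disc. Fix such a $\lambda$, and put $D_t=T-T_t^\eps$. Then $D_0=T$ and
$D_{t+1}=\Psi(D_t)$, where
\[\Psi(D)=|\eps|T+(1+\eps)\,\cL\frac D{1+GD}.\]
By \eqref{rec}, $\Psi$ maps the set $\{0\preceq D\preceq T\}$ to itself. On this
set $(1-T+D)^{-1}\preceq G$, which gives
\begin{equation}\label{Psi}
\Psi(D)-\Psi(D')\preceq\cL\big((D-D')^+\big),\qquad
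\Psi^t(D)\preceq\cL^tD+|\eps|\sum_{i<t}\cL^iT.
\end{equation}

Let $\mu[f]$ be the measure on $(0,\infty)$ with mass $h\,[s^i]\,U f(U)$ at $i/h$.
Thus $\mu[f](0,b]=h\sum_\ell f_\ell\,\Pp(\tau_\ell\le bh)$. It is enough to show
that $\mu[D_{\lfloor ah\rfloor}](0,b]$ converges. We have
$\mu[\cL^if]=\theta_{i/h}\,\mu[f]$, where $\theta_u$ shifts a measure to the left
by $u$ and discards whatever leaves $(0,\infty)$. We compare measures in the norm
$|\mu|=\sup_b|\mu(0,b]|$.

\smallskip
{\em Step 1: a truncated initial condition.} Fix $\delta>0$. Let $Y_0$ be the part
of $T$ of degree at least $\delta h^{2/3}$, and let $Y_t=\Psi^t(Y_0)$. In our
norm, $\mu[Y_0]$ converges to the finite atomless measure $m_0$ given by
\[m_0(0,b]=c\int_\delta^\infty z^{-5/2}\,\Pp(z^{3/2}\Theta\le b)\,dz.\]
By \eqref{tails}, $\mu[\,|\eps|\sum_{i<\lfloor uh\rfloor}\cL^iT]$ converges,
uniformly in $u\le a$, to the measure $\nu_u$ given by
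\[\nu_u(0,b]=3c_1|\lambda|\big(u^{1/3}+b^{1/3}-(u+b)^{1/3}\big).\]

By \eqref{Psi}, the measures $m_u^h=\mu[Y_{\lfloor uh\rfloor}]$ with $u\le a$ are
therefore {\em diffuse}. By this we mean that their masses are bounded, and that
the largest mass of an interval of length $\eta$ tends to 0 when $h\to\infty$ and
then $\eta\to0$. Diffuse measures remain diffuse when convolved with positive
measures of bounded mass. They change by $o(1)$ when shifted by $o(1)$, or when
convolved with a fixed probability distribution contracted by the factor $h$.

In particular $h\mu[Y_t^2]$ is diffuse. Since
$\mu[Y_t]*\mu[Y_t]=h\mu[yY_t^2]$ and $G(1)=4/3$, we obtain
$h\mu[GY_t^2]=\frac43\,\mu[Y_t]*\mu[Y_t]+o(1)$. Also $\|Y_t\|=O(1/h)$, so
\[Y_{t+1}=\cL Y_t+|\eps|T-\cL(GY_t^2)\]
up to an error of norm $O(h^{-7/3})$. Iterating this gives, uniformly in $u\le a$,
\[m_u^h=\theta_um_0+\nu_u-\frac43\int_0^u\theta_{u-w}(m^h_w*m^h_w)\,dw+o(1).\]
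Now $|\theta_u\mu|\le2|\mu|$, and $|\mu*\mu'|$ is at most $|\mu|$ times the mass
of $\mu'$ when $\mu'$ is positive. Hence, as $h,h'\to\infty$,
\[|m_u^h-m_u^{h'}|\le o(1)+C\int_0^u|m_w^h-m_w^{h'}|\,dw.\]
By Gronwall's inequality, $m_a^h(0,b]$ converges.

\smallskip
{\em Step 2: removing the truncation.} Let $t=\lfloor ah\rfloor$ and
$t_0=\lceil\eta h\rceil$. Let $E$ be the part of $D_{t_0}$ of degree less than
$\delta h^{2/3}$. Then $Y_0\preceq D_0$ and $D_{t_0}\preceq Y_0+E$, so \eqref{Psi}
gives $Y_t\preceq D_t$ and $D_{t+t_0}\preceq Y_t+\cL^tE$. As $\eps\le0$, we have
$0\preceq D_i-D_{i+1}\preceq T^0_{i+1}-T^0_i$. Lemma \ref{easy}(i) now yields
\[\|D_t-Y_t\|\le Ct_0/t^2+\|E\|.\]
Choose $j=\lceil C\delta^{3/2}h\rceil$ so that $\Pp(\tau_\ell\le j)\ge1/2$ for all
$\ell<\delta h^{2/3}$. By \eqref{Psi} and \eqref{tails},
\[\tfrac12\|E\|\le\|D_{t_0}\|-\|\cL^jD_{t_0}\|
\le\|D_{t_0}-D_{t_0+j}\|+c_2|\eps|j^{1/3}\le Cj/t_0^2+c_2|\eps|j^{1/3}.\]
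So $\limsup h\|D_t-Y_t\|\le C(\eta+\delta^{3/2}\eta^{-2}+\delta^{1/2})$, which can
be made arbitrarily small. The lemma follows from Step 1.
\end{proof}

Let $F(\lambda;a,b)$ be the limit series, and let $\varrho(a,b)$ be its radius of
convergence. Replacing $h$ by $uh$ shows that
$\varrho(ua,ub)=u^{-4/3}\varrho(a,b)$. We now {\em define}
\[\kappa=\inf\{\varrho(a,b):a+b\le1\}.\]
Lemma \ref{easy}(ii) shows that $\kappa\ge\lambda_0>0$.

\begin{theorem}\label{height}
The constant $\kappa$ is finite, and the following hold for all large integers
$h$.

{\rm(a)} If $0\le\lambda<\kappa$, then $\|Z_t\|_{h-t}\le C/h$ for $0\le t\le h$,
where $C$ depends only on $\lambda$.

{\rm(b)} If $\lambda>\kappa$, then $I_h(m)\ge8^m(1+\eps)^{-m}$ for some $m$ with
$1\le m\le h^{3/2}$.
\end{theorem}

\begin{proof}
In this proof, the {\em degree} of a term means its degree in $\eps$.

(a) Choose $J$ with $\lambda(1+2/J)^{4/3}<\kappa$. Then
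\[M=2+3\max_{1\le i\le J}F\Big(\lambda;\frac iJ,\frac{J-i+2}J\Big)\]
is finite. We have $\psi_j(\ell)\le3\Pp(\tau_\ell\le j+1)$, and $Z_t$ increases
with $t$. So Lemma \ref{conv} shows the following. For each fixed $K$, all large
$h$ and all $t\le h$, the terms of degree at most $K$ contribute at most $(M-1)/h$
to $\|Z_t\|_{h-t}$.

We prove $\|Z_t\|_{h-t}\le M/h$ by induction on $t$. Suppose it holds for all
$i<t$. Put $Z_i'=\eps\,\partial Z_i/\partial\eps$. As \eqref{Z} holds
coefficientwise, we may differentiate it. Using \eqref{norms}, we get for $i<t$
\[Z'_{i+1}\preceq\eps T+\cL Z_i'+\cL Q_i,\qquad
\|Q_i\|_{h-i}\le\frac Ch\Big(\|Z_i'\|_{h-i}+\frac1h\Big),\]
where $C$ depends only on $M$ and $\lambda$. By \eqref{tails} and \eqref{norms},
\[\|Z'_{t'}\|_{h-t'}\le\frac Ch+\frac Ch\sum_{i<t'}\|Z'_i\|_{h-i}
\qquad(t'\le t).\]
Hence $\|Z_t'\|_{h-t}\le K/h$, with $K$ depending only on $M$ and $\lambda$. So
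the terms of degree greater than $K$ contribute at most $1/h$ to $\|Z_t\|_{h-t}$.
This completes the induction.

\smallskip
(b) By scaling, there are $a,b>0$ with $a+b<1$ and $F(\lambda;a,b)=\infty$. Let
$\eta>0$ be small, with $a+b+10\eta\le1$. Let $j$ be the power of two in
$(\eta h/2,\eta h]$, and let $t_0=\lfloor ah\rfloor$. Put
\[\tilde\phi=\frac{(2+y)^2(G^0_{t_0})^2}{16y}\preceq\phi.\]
By Lemma \ref{easy}(i), this is the step distribution of our walk with an extra
killing probability of at most $C/h$ per step. Let $V(s)\preceq U(s)$ and
$\tilde\psi_i(\ell)$ be the analogues of $U(s)$ and $\psi_i(\ell)$ for this walk.
Then $\tilde\phi(V(s))=1/s$, and $\tilde\psi_i(\ell)$ is the sum of the
coefficients of $s^0,\dots,s^i$ in $V^\ell$. We claim that
\begin{equation}\label{V}
\tilde\psi_i(\ell)\ge c\,\psi_i(\ell)\quad(i\le h),\qquad
\sum_{3j\le i<4j}[s^i]V\ge c\,j^{-2/3}.
\end{equation}
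For $\ell\ge1$ we have
\[\sum_e(\phi_e-\tilde\phi_e)\,\psi_i(\ell+e)\le\frac Ch\psi_i(\ell-1)
\le\frac{3C}h\psi_{i+1}(\ell).\]
So $\tilde\psi_i\ge(1-3C/h)^i\psi_i$ by induction on $i$, which proves the first
claim. Next, $\tilde\phi(V(1))=1$ and $V(1)\ge\tilde\phi_{-1}\ge1/4$. Hence
$\phi(V(1))\le1+C/h$, and $U(1)-V(1)\le Ch^{-2/3}$ with $C$ independent of $\eta$.
The second claim now follows from \eqref{tails} if $\eta$ is small enough.

Let $z_t$ be $Z_t$ with $y$ replaced by $V(s)$, and let $\cS z=(z-z|_{s=0})/s$ be
the shift. For $f\succeq0$ we have
$[\tilde\phi f]_{\ge0}\succeq\tilde\phi\cdot(f-f(0))$. The tree with two vertices
gives $T^0_{t+1}\succeq y/128$. So the equality in \eqref{Z} yields
$z_{t+1}\succeq\cS(z_t+z_t^2)+\eps V/128$ for $t\ge t_0$. Since $z_t$ increases
with $t$, we get
\begin{equation}\label{shift}
z_{t+i}\succeq\cS^iz_t+\sum_{e=1}^i\cS^e(z_t^2)
+\frac\eps{128}\sum_{e=0}^{i-1}\cS^eV\qquad(t\ge t_0).
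\end{equation}
Say that $(t,i)$ has {\em strength $M$ in degree $K$} if the terms of degree at
most $K$ contribute at least $M/i^2$ to each of the coefficients of
$s^0,\dots,s^{i-1}$ in $z_t$.

\smallskip
{\em Step 1: reaching strength 32.} By \eqref{V} and the last term of
\eqref{shift}, each of the first $3j$ coefficients of $z_{t_0+4j}$ receives at
least
\begin{equation}\label{source}
c\,\eps j^{-2/3}\ge c'\lambda\eta^{4/3}j^{-2}
\end{equation}
from terms of degree 1.

Let $L$ be any constant. There is a $K$ such that, for large $h$, the terms of
degree at most $K$ contribute at least $L$ to $F_h(\lambda;a,b)$. By \eqref{V}
they contribute at least $cL/h$ to the sum of the first $\lfloor bh\rfloor+1$
coefficients of $z_{t_0}$. Hence they contribute at least $c\eta L/h$ to some $j$
consecutive coefficients starting at an index at most $bh$. Put
$t_1=t_0+\lfloor bh\rfloor+4j$. By the first term of \eqref{shift} and
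monotonicity, they contribute at least this much to the sum of the first $j$
coefficients of $z_{t_1}$.

Multiplying this bound by \eqref{source} gives a lower bound for each coefficient
of $s^j,\dots,s^{3j-1}$ in $z_{t_1}^2$. By the middle term of \eqref{shift}, all
$2j$ of these coefficients contribute to each of the first $j$ coefficients of
$z_{t_1+3j}$. So $(t_1+3j,j)$ has strength $c''L$ in degree $K+1$, where $c''>0$
does not depend on $L$ or $h$. We choose $L$ so that $c''L\ge32$.

\smallskip
{\em Step 2: squaring.} Suppose that $(t,i)$ has strength $M$ in degree $K$, where
$t\ge t_0$ and $i$ is even. In degree at most $2K$, the coefficient of $s^e$ in
$z_t^2$ is at least $(e+1)M^2/i^4$ for $e<i$. By \eqref{shift}, each of the first
$i/2$ coefficients of $z_{t+i}$ is then at least
\[\sum_{e=i/2}^{i-1}(e+1)\frac{M^2}{i^4}\ge\frac{M^2}{4i^2}.\]
So $(t+i,i/2)$ has strength $M^2/16$ in degree $2K$.

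Apply this $d$ times, starting from Step 1, where
$10\log_2h\le2^d<20\log_2h$. The strength becomes $16\cdot2^{2^d}\ge h^{10}$, the
degree becomes $K'=O(\log h)$, and the time $t$ stays below $t_1+5j\le h-1$. The
constant term of $z_t$ is $Z_t|_{y=0}$. With $B(m)=[x^m]T_t(x,0)$, we therefore
have
\begin{equation}\label{big}
\sum_mB(m)8^{-m}\sum_{1\le i\le K'}\binom mi\eps^i\ge h^8.
\end{equation}

\smallskip
{\em Step 3: bounding the size.} Lemma \ref{easy}(ii) gives
$B(m)8^{-m}\le C(1+\lambda_0h^{-4/3})^{-m}$, and the inner sum in \eqref{big} is
at most $(m+1)^{K'}$. So the terms with $m\ge h^{3/2}-1$ contribute $o(1)$. Hence
$B(m)8^{-m}(1+\eps)^m\ge h^6$ for some $m<h^{3/2}-1$. Since $B(m)\le I_h(m+1)$,
this proves (b).

\smallskip
Finally, take $a=b=1/4$ and fix $\eta$ as above. For large $\lambda$,
\eqref{source} alone gives strength 32, and Step 2 leads to \eqref{big}. This is
incompatible with the conclusion of (a), so $\kappa<\infty$.
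\end{proof}

\begin{corollary}
The limit \eqref{kappa} exists and equals $\kappa$.
\end{corollary}

\begin{proof}
If $\lambda<\kappa$, then $T_h(x,0)\le1/5+C/h$ by (a). So $G_h(x,0)$ is finite,
and $\rho_h\ge x$. If $\lambda>\kappa$, then concatenating the trees counted in
(b) shows that $\rho_h\le x$.
\end{proof}

We also need an upper bound when the permitted height varies along the path.

\begin{lemma}\label{wall}
Fix $0\le\lambda<\kappa$, $J$ and $C_0$. Let $h_1,\dots,h_J$ be integers in
$[h,C_0h]$, and let $m=m_1+\dots+m_J$ with all $m_i\ge1$. Cut the vertices of a
forest of size $m$, in preorder, into blocks of sizes $m_1,\dots,m_J$. For large
$h$, the sum of $W(P)$ over the forests in which, for each $i$, all vertices of
block $i$ have level at most $h_i$ is at most
\[h^C\,8^m\prod_i(1+\lambda h_i^{-4/3})^{-m_i},\]
where $C$ depends only on $\lambda$, $J$ and $C_0$.
\end{lemma}

\begin{proof}
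Give each vertex of block $i$ the weight $x_i=(1+\lambda h_i^{-4/3})/8$. It
suffices to show that the weighted sum of $f_P(0)$ is at most $h^C$. Mark the
first vertex of each block, and place an extra root at level 0 above the forest.
The marked vertices and their ancestors form a tree, the {\em skeleton}. It is
determined by the levels of the marked vertices and of the last common ancestors
of consecutive marked vertices. So there are at most $(C_0h+1)^{2J}$ marked
skeletons. Fix one.

The other vertices form forests hanging from the skeleton, one in each corner.
Each such forest is consecutive in preorder and unmarked, so it lies in a single
block $i$, which is determined by the corner. If it hangs from level $d$, it has
height at most $h_i-d$, or is empty. By Theorem \ref{height}(a), the generating
function of such forests is at most $G/(1-GZ)$ coefficientwise, for some
$Z\succeq0$ with $\|Z\|_d\le C/h$.

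We now drop the constraints on the block sizes and work up the skeleton. The
generating function of the subtree rooted at level $d\ge1$ is measured in
$\|\cdot\|_{d-1}$. A vertex with exactly one child in the skeleton acts by at most
\[f\mapsto8x_i\,\cL\frac f{(1-GZ)(1-G\bar Z)},\]
where $Z$ and $\bar Z$ belong to its two corners. By \eqref{norms}, this
multiplies the seminorm by at most $1+C/h$. There are at most $JC_0h$ such
vertices. There are at most $2J$ other vertices. Since $\Delta f\preceq8\cL f$ for
$f\succeq0$, each of these contributes at most a constant times the product of
the seminorms of its children in the skeleton. At the extra root we take the
product of the constant terms. Thus each skeleton contributes $O(1)$.
\end{proof}

\section{Enumerative results}

Fix $k\ge2$, and put $\omega_j=k-j+\sqrt8$ for $1\le j\le k$. For $j<k$, consider
the geometric distribution on $\{1,2,\dots\}$ with mean $\omega_j$. Its variance
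is $\sigma_j^2=\omega_j\omega_{j+1}$. Let $P$ be a path whose up and down runs have
lengths $\xi_1,\xi_1',\dots,\xi_i,\xi_i'$. The probability that $2i$ independent
variables with this distribution take these values is
\[\pi_j(P)=\omega_j^{-2|P|}\,\omega_{j+1}^{2|\partial P|}.\]
So Lemma \ref{chain} becomes
\begin{equation}\label{prob}
\omega_1^{-2n}S_n(q_k)=\sum\pi_1(P_1)\cdots\pi_{k-1}(P_{k-1})\,8^{-|P_k|}W(P_k),
\end{equation}
summed over the same chains. Put
\[\alpha=\sum_{j<k}\frac1{4\sigma_j^2}=\frac{k-1}{4\sqrt8\,\omega_1},\qquad
\beta=\sqrt8\,\kappa,\qquad\cE=5\,\varpi^{4/5}\alpha^{2/5}\beta^{3/5}.\]

\begin{lemma}\label{var}
Let $g\ge0$ be absolutely continuous on $[0,1]$ with $g(0)=g(1)=0$, and let
$\delta\ge0$. Then
\[\int_0^1\big(\alpha g'^2+\beta(g+\delta)^{-4/3}\big)\ge
\cE-12\sqrt{\alpha\beta}\,\delta^{1/3}.\]
For $\delta=0$, equality holds for a function $g_*$ that is symmetric about $1/2$
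and increasing on $[0,1/2]$. On that interval $g_*(u)\asymp u^{3/5}$ and
$g_*'(u)=O(u^{-2/5})$.
\end{lemma}

\begin{proof}
Let $H=\delta+\max g$. The integrand is at least
\[\beta H^{-4/3}+2\sqrt{\alpha\beta}\,|g'|\sqrt{(g+\delta)^{-4/3}-H^{-4/3}}.\]
So the integral is at least
$\beta H^{-4/3}+4\sqrt{\alpha\beta}\,(\varpi H^{1/3}-3\delta^{1/3})$. This is
smallest when $H^{5/3}=\sqrt{\beta/\alpha}/\varpi$, which gives the stated bound.

For this $H$, the solution of $\alpha g'^2=\beta(g^{-4/3}-H^{-4/3})$ that rises
from 0 reaches $H$ at time
\[\sqrt{\alpha/\beta}\,H^{5/3}\int_0^1(z^{-4/3}-1)^{-1/2}dz=\frac12,\]
because the last integral equals $\varpi/2$. Reflecting this solution gives $g_*$,
and the estimates follow from the differential equation.
\end{proof}

\begin{theorem}\label{asym}
Formula \eqref{main} holds for all fixed $k\ge1$ and $r\ge0$.
\end{theorem}

\begin{proof}
Place $r$ copies of $q_k$ above and to the left of a $q_k$-avoider, each above and
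to the left of the next. As $q_k$ is indecomposable, the result has exactly $r$
occurrences of $q_k$. Conversely, $r$ occurrences can be destroyed by deleting $r$
entries. Hence
\[S_{n-r(k+3)}(q_k)\le S_{n,r}(q_k)\le n^{2r}S_{n-r}(q_k),\]
and we may assume $r=0$. The case $k=1$ follows from \cite{B97}, so let $k\ge2$
and $N=\lfloor n/\omega_1\rfloor$. Since
$\cE\omega_1^{-1/5}=\gamma(k-1)^{2/5}\omega_1^{-3/5}$, we must show that the sum
\eqref{prob} is $\exp(-(\cE+o(1))N^{1/5})$.

\smallskip
{\em Upper bound.} Fix $\lambda<\kappa$, $\delta>0$ and a large integer $J$. Let
$N_j$ be the number of peaks of $P_j$. Call a chain {\em regular} if the following
hold for every $j<k$.
\begin{enumerate}
\item Every partial sum of the $\xi_i$, or of the $\xi'_i$, of $P_j$ is within
$n^{3/4}$ of its mean.
\item Every run of $P_j$, and every sum of at most $3N/J$ consecutive differences
$\xi_i-\xi_i'$, is at most $\delta N^{3/5}$ in absolute value.
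\end{enumerate}
There are at most $(n+1)^k$ choices for the $N_j$, and
$\sum_{|P|=m}8^{-m}W(P)\le G(0)$ for each $m$. By Chernoff's bound, the irregular
chains contribute at most $n^C\exp(-c\delta^2JN^{1/5})$ to \eqref{prob}. This is
negligible if $J$ is large in terms of $\delta$.

Consider a regular chain. By (1) and induction on $j$, we have
$N_j=N+O(n^{3/4})$ and $|P_j|=\omega_jN+O(n^{3/4})$. Define the {\em time} of a
point on a path to be its abscissa divided by the length of the path. By (1), the
$i$th peak of $P_j$ occurs at time $i/N+o(1)$. Moreover, each point of
$\partial P_j$ comes from a point of $P_j$ of the same height, whose time differs
by $o(1)$. So for each point of $P_k$ and each $j<k$, there is a point of $P_j$
that is at least as high and whose time differs by $o(1)$.

Let $g_j$ be linear on each interval $[(i-1)/J,i/J]$, with $N^{3/5}g_j(i/J)$ equal
to the height of $P_j$ at the end of its $\lfloor iN_j/J\rfloor$th down run. Let
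$\bar g$ be the convex combination $\sum_jg_j/(4\sigma_j^2\alpha)$. Cut the
vertices of $P_k$ into $J$ blocks whose sizes differ by at most one. By (2), all
heights are $O(N^{3/5})$, so the $i$th block occupies times within $o(1)$ of
$[(i-1)/J,i/J]$. By (2) again, the levels in that block are at most
$N^{3/5}(g_j(u)+2\delta)$ for every $j<k$ and every $u$ in that interval. So they
are at most the minimum of $N^{3/5}(\bar g+2\delta)$ on the interval.

There are polynomially many choices for the $N_j$ and the $g_j$. Fix one. By Lemma
\ref{wall}, the sum of $8^{-|P_k|}W(P_k)$ over the possible $P_k$ is at most
\[\exp\Big(-N^{1/5}\Big(\sqrt8\,\lambda\int_0^1(\bar g+2\delta)^{-4/3}-o(1)\Big)\Big).\]
The differences $\xi_i-\xi_i'$ have variance $2\sigma_j^2$. Applying Chernoff's
bound to each of the $J$ increments of $g_j$, we see that the sum of $\pi_j(P_j)$
is at most
\[\exp\Big(-N^{1/5}\Big(\frac1{4\sigma_j^2}\int_0^1g_j'^2-o(1)\Big)\Big).\]
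By convexity, $\sum_j\int g_j'^2/(4\sigma_j^2)\ge\alpha\int\bar g'^2$. Apply Lemma
\ref{var}, and let $\lambda\to\kappa$ and $\delta\to0$. This proves the upper
bound.

\smallskip
{\em Lower bound.} Fix $\lambda>\kappa$ and $\eta>0$, and put
$\chi_j=1+(k-j)\eta$. We use chains in which $P_j$ has $N$ peaks for $j<k$, so
that $|P_j|=n_j=n-(j-1)N=\omega_jN+O(1)$. For $0\le z\le N$ put
\[H(z)=N^{3/5}g_*\Big(\frac{z+N^{1/5}}{N+2N^{1/5}}\Big),\qquad
\Lambda(z)=\min(z,N-z)+N^{1/5},\]
and extend both functions by constants outside $[0,N]$. Then
$H\asymp\Lambda^{3/5}$ and $H'=O(\Lambda^{-2/5})$. Hence, uniformly,
\begin{equation}\label{slow}
H(z')=(1+o(1))H(z)\qquad\text{whenever }z'-z=O(\Lambda(z)^{9/10}).
\end{equation}

Fix $j<k$, and put
\[K_j=\lfloor\chi_jH(0)\rfloor=O(N^{3/25}),\qquad
d_i=\frac{\chi_j}2\big(H(i)-H(i-1)\big),\qquad
d_0=\frac{\omega_jN-n_j+K_j}N.\]
For $1\le i\le N$, let $\xi_i$ and $\xi_i'$ be independent geometric variables
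with the tilted means $\omega_j+d_i-d_0$ and $\omega_j-d_i-d_0$. These means tend
to $\omega_j$ uniformly, and both $\sum\xi_i$ and $\sum\xi'_i$ have mean
$n_j-K_j$. By the local limit theorem, both sums equal their mean with probability
at least $c/N$. By Bernstein's inequality, the following hold except with
probability $\exp(-c\log^2N)$.
\begin{enumerate}
\item[(3)] For every $l$, every sum of $l$ consecutive $\xi_i$, or $\xi_i'$, is
within $\sqrt l\,\log^2N$ of its mean.
\item[(4)] The logarithm of the likelihood ratio between the tilted and the
original distribution is within $N^{1/10}\log^2N$ of its mean.
\end{enumerate}
The mean in (4) is the relative entropy, which is
\[(1+o(1))\sum_{i=1}^N\frac{d_i^2+d_0^2}{\sigma_j^2}\le
(1+o(1))\frac{\chi_j^2N^{1/5}}{4\sigma_j^2}\int_0^1g_*'^2.\]

Take any outcome with the exact sums that satisfies (3) and (4). Add $K_j$ to
$\xi_1$ and to $\xi_N'$, and let $P_j$ be the path with these runs. The addition
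changes $\pi_j$ by a factor $\exp(-O(K_j))$. So the paths obtained satisfy
\[\sum\pi_j(P_j)\ge\exp\Big(-N^{1/5}\Big(\frac{\chi_j^2}{4\sigma_j^2}
\int_0^1g_*'^2+o(1)\Big)\Big).\]

Apply (3) from whichever end is nearer. The $i$th partial sums are then within
$\Lambda(i)^{1/2}\log^2N=o(H(i))$ of their means, and each $\xi_i$ and $\xi_i'$ is
$o(H(0))$. So for $0<i<N$, the $i$th down run of $P_j$ ends at height
$(\chi_j+o(1))H(i)$ and abscissa $2\omega_ji+O(H(i))$. By \eqref{slow}, outside
its first and last $K_j$ steps, $P_j$ has height $(\chi_j+o(1))H(z)$ at abscissa
$2\omega_jz$. The same holds for $\partial P_j$ at abscissa $2\omega_{j+1}z$. On
their first and last $K_j$ steps, both paths are as high as a Dyck path can be.

It follows that the $P_j$ are Dyck paths, and that $P_{j+1}\le\partial P_j$ for
$j<k-1$. Moreover $P_k\le\partial P_{k-1}$ for every $P_k$ of size $n_k$ whose
height at abscissa $2\sqrt8\,z$ is at most $(1+o(1))H(z)$.

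We build such forests $P_k$ from left to right. Suppose that $\sqrt8\,z$ vertices
have been used, and let $h=\lfloor H(z)\rfloor$. If at least $h^{3/2}$ vertices
remain, choose $m$ by Theorem \ref{height}(b), and append an arbitrary tree of
size $m$ and height at most $h$. This multiplies the sum of $8^{-|P|}W(P)$ by at
least $\exp(-\lambda mh^{-4/3})$. As $m=O(\Lambda(z)^{9/10})$, \eqref{slow} shows
that the height condition is respected. When fewer than $h^{3/2}$ vertices remain,
we have $\Lambda(z)=O(N^{1/5})$. So only $O(N^{9/50})$ vertices remain, and we add
them as isolated vertices. By \eqref{slow} again,
\[\sum8^{-n_k}W(P_k)\ge
\exp\Big(-N^{1/5}\Big(\sqrt8\,\lambda\int_0^1g_*^{-4/3}+o(1)\Big)\Big).\]
Multiply the $k$ bounds, let $\lambda\to\kappa$ and $\eta\to0$, and apply Lemma
\ref{var}. This proves the lower bound.
\end{proof}

To pass from \eqref{main} to $P$-recursiveness, we use a standard consequence of
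theorems of Chudnovsky and Katz on $G$-functions; see \cite[Section 3]{An} and
\cite{Ga}. Let $f$ be a $D$-finite series with integer coefficients and radius of
convergence $\rho\in(0,\infty)$. Then, to the left of $\rho$ and near it, $f$ is a
finite sum of terms $(\rho-x)^a\log^j(\rho-x)f_{a,j}(x)$, with $a$ rational,
$j\ge0$ an integer, and $f_{a,j}$ analytic at $\rho$.

\begin{theorem}\label{notP}
For $k\ge2$ and $r\ge0$, the sequence $S_{n,r}(q_k)$ is not $P$-recursive. In
particular, $S_n(q_k)$ is $P$-recursive if and only if $k=1$.
\end{theorem}

\begin{proof}
Let $f(x)=\sum_nS_{n,r}(q_k)x^n$. By Theorem \ref{asym}, its radius of convergence
is $\rho=(k-1+\sqrt8)^{-2}$, and every derivative of $f$ is bounded on $[0,\rho)$.
Suppose that $f$ is $D$-finite, and expand it at $\rho$ in monomials
$(\rho-x)^a\log^j(\rho-x)$. By Pringsheim's theorem $f$ is singular at $\rho$, so
some monomial that is not analytic at $\rho$ occurs. Among these, take the one
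with the least $a$, and then with the greatest $j$. It makes every derivative of
$f$ of order greater than $a$ unbounded, which is a contradiction. The case $k=1$
of the last assertion is in \cite{B97}.
\end{proof}

Every pattern of length at most four that is not Wilf-equivalent to 1324 has a
$P$-recursive counting sequence \cite{B97,Ge}. So we obtain the following.

\begin{corollary}
A shortest pattern $q$ for which $S_n(q)$ is not $P$-recursive has length four or
five. It has length five if and only if $S_n(1324)$ is $P$-recursive.
\end{corollary}

Our method does not decide the case of 1324, whose growth rate is still unknown.

\begin{thebibliography}{99}

\bibitem{An} Y. Andr\'e, S\'eries Gevrey de type arithm\'etique, I,
{\em Ann. of Math.} 151 (2000), 705--740.

\bibitem{BE} J. Bloom and S. Elizalde, Pattern avoidance in matchings and
partitions, {\em Electron. J. Combin.} 20(2) (2013), P5.

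\bibitem{B97} M. B\'ona, Exact enumeration of 1342-avoiding permutations: a close
link with labeled trees and planar maps, {\em J. Combin. Theory Ser. A} 80 (1997),
257--272.

\bibitem{B05} M. B\'ona, The limit of a Stanley--Wilf sequence is not always
rational, and layered patterns beat monotone patterns, {\em J. Combin. Theory
Ser. A} 110 (2005), 223--235.

\bibitem{Ch} G. Chapuy, On the scaling of random Tamari intervals and Schnyder
woods of random triangulations (with an asymptotic D-finite trick), preprint,
2024.

\bibitem{CCGI} N. Clisby, A. R. Conway, A. J. Guttmann and Y. Inoue, Classical
length-5 pattern-avoiding permutations, arXiv:2109.13485.

\bibitem{CC} A. Contat and N. Curien, Universality for catalytic equations and
fully parked trees, preprint, 2025.

\bibitem{CGZ} A. R. Conway, A. J. Guttmann and P. Zinn-Justin, 1324-avoiding
permutations revisited, {\em Adv. in Appl. Math.} 96 (2018), 312--333.

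\bibitem{CJS} R. Cori, B. Jacquard and G. Schaeffer, Description trees for some
families of planar maps, {\em Proceedings of FPSAC}, Vienna, 1997.

\bibitem{DR} B. Derrida and M. Retaux, The depinning transition in presence of
disorder: a toy model, {\em J. Stat. Phys.} 156 (2014), 268--290.

\bibitem{Fe} W. Feller, {\em An Introduction to Probability Theory and Its
Applications}, Vol. II, 2nd ed., Wiley, 1971.

\bibitem{Ga} S. Garoufalidis, $G$-functions and multisum versus holonomic
sequences, {\em Adv. Math.} 220 (2009), 1945--1955.

\bibitem{GP} S. Garrabrant and I. Pak, Pattern avoidance is not $P$-recursive,
arXiv:1505.06508.

\bibitem{Ge} I. M. Gessel, Symmetric functions and $P$-recursiveness,
{\em J. Combin. Theory Ser. A} 53 (1990), 257--285.

\bibitem{NZ} J. Noonan and D. Zeilberger, The enumeration of permutations with a
prescribed number of ``forbidden'' patterns, {\em Adv. in Appl. Math.} 17 (1996),
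381--407.

\bibitem{Si} B. Simon, A new approach to inverse spectral theory, I,
{\em Ann. of Math.} 150 (1999), 1029--1057.

\bibitem{Tu} W. T. Tutte, A census of planar maps, {\em Canad. J. Math.} 15
(1963), 249--271.

\bibitem{Ul} H. A. S. \'Ulfarsson, Protected tails and polynomial-time enumeration
of permutations avoiding a direct sum of an increasing pattern and 231,
arXiv:2609.15642.

\bibitem{Va} V. Vatter, An assortment of problems in permutation patterns:
unimodality, equivalence, derangements, and sorting, arXiv:2602.16355.

\bibitem{ZJ} P. Zinn-Justin, $q$-difference equations for two classes of pattern
avoiding permutations, arXiv:2608.09078.

\end{thebibliography}

\end{document}
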